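\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\Mbar}{\overline{M}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dis}{dis}

\begin{document}

\title{Effective boundedness of smoothable stable varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Canonical models of fixed dimension and volume, together with their stable degenerations, are parameterized by a projective moduli space. The finiteness statement behind this is an analogue of Matsusaka's theorem: one multiple $\nu K_X$ embeds all the varieties $X$ in question. For smoothable stable varieties this was proved by Karu \cite{Kar}, assuming a part of the minimal model program that has since been established \cite{BCHM}. His argument does not say how large $\nu$ is, or how large the index of a singular point can be. We estimate both in terms of the volume.

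A stable $n$-fold is a connected complex projective variety $X$ of dimension $n$ with semi-log-canonical singularities and ample $K_X$. We call it smoothable if it has a $\bQ$-Gorenstein deformation to a variety with canonical singularities. This includes the varieties of \cite{Kar}, where the general fiber is also Gorenstein. Our main result is the following.

\begin{thm}\label{thm-main}
For every $n\geq 2$ there is a constant $C=C(n)$ with the following property. If $v\geq 2$ and $X$ is a smoothable stable $n$-fold with $K_X^n\leq v$, then the canonical ring $\bigoplus_{l\geq 0}H^0(X,lK_X)$ is generated in degrees at most $v^{Cv}$. In particular, the index of $K_X$ at every point of $X$ is at most $v^{Cv}$.
\end{thm}

No polynomial bound is possible, even for normal limits of nonsingular varieties.

\begin{thm}\label{thm-lower}
For every $n\geq 2$ there is $c=c(n)>0$ such that for all large $v$ there is a normal stable $n$-fold $X$ with $K_X^n\leq v$ that deforms to a nonsingular variety and has a point of index at least $\exp(c\sqrt v)$.
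\end{thm}

The constant in Karu's theorem turns out to be doubly exponential in a power of the volume.

\begin{cor}\label{cor-nu}
Let $\nu(n,v)$ be the least positive integer such that $\nu(n,v)K_X$ is Cartier and very ample for every smoothable stable $n$-fold $X$ with $K_X^n\leq v$. For $n\geq 2$ and large $v$,
\[ c(n)\sqrt v\ \leq\ \log\log\nu(n,v)\ \leq\ C(n)\,v\log v. \]
\end{cor}

Boundedness without the smoothability hypothesis is due to Alexeev \cite{Ale} for surfaces and to Hacon, McKernan and Xu \cite{HMX2} in general. These theorems state no rate of growth. Effective results have been published for surfaces \cite{AM,Lee,RU,ES}. For example, Rana and Urz\'ua \cite{RU} consider a non-rational normal stable surface whose only singularity is a T-singularity, and bound its index by an exponential function of $K^2$. For those surfaces their bound is better than ours by the factor $\log v$ in the exponent. We know of no published estimate for stable limits in dimension $n\geq 3$.

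The result has two limitations. It is effective in $v$ only, since $C(n)$ involves the constants of Theorem~\ref{thm-quoted} below. We also do not know the optimal power of $v$ in the exponent: the two theorems place it between $1/2$ and $1$.

\subsection{Sketch of the proof.}
We show that $X$ is a fiber of an $(n+1)$-dimensional canonical model of volume at most $v^{Cv}$. The canonical ring of such a model is generated in degrees polynomial in its volume, and we restrict the generators to $X$. For this step we combine Koll\'ar's method of effective base point freeness \cite{Ko93} with an idea of Han, Qi and Zhuang \cite{HQZ}, who bound local volumes, and hence indices, by means of a graded linear series.

To find a smoothing of small volume, we put the general fiber of a given smoothing in a family of hypersurfaces over a base $B$ of dimension $O(v)$ and degree $v^{O(v)}$. As in \cite{Kar}, we then modify $B$ in order to see all stable limits at once. In place of weak semistable reduction we use a single blow-up $B'\to B$ of controlled degree. It is built from iterated discriminants and stable rational curves, as in the approach to resolution of Jung, Bogomolov--Pantev \cite{BP} and Abramovich--de~Jong \cite{AdJ}. We prove that a point of $B'$ determines the stable limit up to countably many choices, hence up to finitely many, because the moduli space is projective. A linear section of $B'$ then gives the smoothing.

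For the lower bound we put a long Wahl chain in a fiber of a rational ruled surface. The polarization comes from the argument with very general points of Ein--Lazarsfeld \cite{EL} and Xu \cite{Xu}, and the smoothing is constructed as in \cite{LP,HP}.

\section{Preliminaries}

We work over $\bC$ unless stated otherwise. We fix $n\geq 2$, and $v\geq 2$ is a real number. The letter $C$ denotes constants depending only on $n$. A quantity is \emph{polynomially bounded} if it is at most $v^C$. We follow \cite{KM} for singularities of pairs, and write $A_{X,D}(E)$ for the log discrepancy of a divisor $E$ over $X$.

\begin{thm}\label{thm-quoted}
\begin{enumerate}
\item \cite{BCHM} A klt pair, projective over a quasi-projective base and with relatively big log canonical $\bQ$-divisor, has a relative log canonical model.
\item \cite{HM,Tak,Tsu} There is $m_0=m_0(N)$ such that $|mK_Y|$ is birational for every $m\geq m_0$ and every nonsingular projective $N$-fold $Y$ of general type.
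\item \cite[Theorem 1.3]{HMX1} There is $\epsilon(N)>0$ such that $(K_E+\Delta)^N\geq\epsilon(N)$ for every projective log canonical pair $(E,\Delta)$ of dimension $N$ with $K_E+\Delta$ ample and with coefficients of the form $1$ or $1-1/k$.
\item \cite{Siu} Plurigenera are constant in smooth projective families.
\end{enumerate}
\end{thm}

Let $(Z,D)$ be log canonical with $D$ reduced, and let $E$ be a projective component of $D$ on which $K_Z+D$ is ample. Adjunction to the normalization of $E$ and part (3) give
\begin{equation}\label{eq-eps}
(K_Z+D)^{\dim E}\cdot E\geq\epsilon(\dim E).
\end{equation}

We use B\'ezout's theorem in two forms. Let $W$ be an irreducible subvariety of an affine or projective space, and consider polynomials of degree at most $D$. Every component of their common zero set in $W$ has degree at most $D^{\dim W}\deg W$. The same bound holds for the closure of the image of $W$ under the rational map to projective space that they define.

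Let $\eta\neq 0$ be a rational pluricanonical form of weight $l$ on $X$, and let $E$ be a divisor over $X$. Put $A_\eta(E)=1+\ord_E(\eta)/l$, where the order is that of a form on a normal model containing $E$. Thus $\eta$ is regular along $E$ if $A_\eta(E)\geq1$, and has at most a logarithmic pole if $A_\eta(E)\geq 0$. On a generically finite cover, $A_\eta$ is multiplied by the ramification index. If $\dv\eta$ is the divisor of $\eta$ as a section of $l(K_X+D)$, with $K_X+D$ being $\bQ$-Cartier, then
\begin{equation}\label{eq-A}
A_\eta(E)=A_{X,D}(E)+\tfrac1l\ord_E(\dv\eta).
\end{equation}

\subsection{Smoothings and the moduli space}

\begin{dfn}
A \emph{smoothing} of a stable $n$-fold $X$ is a flat projective morphism $\cX\to S$ to a nonsingular pointed curve $(S,0)$, with $K_\cX$ $\bQ$-Cartier and relatively ample, such that the fiber over $0$ is $X$ and the other fibers have canonical singularities.
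\end{dfn}

For a smoothing, $\cX$ is canonical and $(\cX,X)$ is log canonical. A finite base change of a smoothing is again a smoothing. The sheaves $\cO_\cX(lK_\cX)$ are Cohen--Macaulay \cite[Corollary 5.25]{KM}, so they restrict to $\cO_X(lK_X)$.

Stable $n$-folds of a given volume form a proper Deligne--Mumford stack with a projective coarse moduli space $\Mbar$. In particular, a family over a punctured curve extends after a finite base change, and the special fiber is unique. For these facts see \cite{Ko23,HMX2}.

\subsection{Canonical rings of canonical models}

In this subsection $X$ is a projective variety of dimension $N=n+1$ with canonical singularities and ample $K_X$, and $V=K_X^N$.

\begin{lem}\label{lem-lct}
Let $0\neq\sigma\in H^0(X,qK_X)$ and $\tau=(q+1)^NV/\epsilon(n)$. Then $A_\sigma(E)\leq\tau A_X(E)$ for every divisor $E$ over $X$.
\end{lem}

\begin{proof}
Choose a resolution $Y\to X$ on which the zero set $\partial$ of the regular form $\sigma$ has simple normal crossings. Then $K_Y+\partial\sim_\bQ G$, where $G=\sum A_\sigma(E_i)E_i$ and $E_i$ runs over the components of $\partial$. For small $t>0$ the pair $(Y,\partial-tG)$ is klt, and its log canonical divisor is proportional to $K_Y+\partial$. So $(Y,\partial)$ has a log canonical model $(Z,\partial_Z)$, and
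\[ (K_Z+\partial_Z)^{N-1}\cdot G_Z=\vol(K_Y+\partial)\leq(q+1)^NV. \]
By \eqref{eq-eps} we get $G_Z\leq\tau\partial_Z$. In particular $\tau\geq1$.

Let $0\neq\eta\in H^0(X,lK_X)$. Its divisor as a section of $l(K_Z+\partial_Z)$ is at least $l\partial_Z\geq(l/\tau)G_Z$. Hence \eqref{eq-A} on $(Z,\partial_Z)$ gives $A_\eta(E)\geq A_\sigma(E)/\tau$. For $l$ sufficiently divisible and $\eta$ general, $A_\eta(E)=A_X(E)$.
\end{proof}

\begin{lem}\label{lem-index}
The index of $K_X$ at every closed point $x\in X$ is at most $CV^N$.
\end{lem}

\begin{proof}
The local volume $\widehat{\vol}(x,X)$ is the infimum of $A_X(E)^N\vol(\ord_E)$ over the divisors $E$ with center $x$ \cite{LX}. Here $\vol(\ord_E)$ is the limit of $N!\,k^{-N}\dim\cO_{X,x}/\{\ord_E\geq k\}$. By \cite[Corollary 1.4]{XZ}, the index is at most $N^N/\widehat{\vol}(x,X)$.

Choose $s_0,\dots,s_N\in H^0(X,m_0K_X)$ defining a dominant map to $\bP^N$, and put $z_i=s_i/s_0$. The Wronskian $\sigma=s_0^{N+1}dz_1\wedge\dots\wedge dz_N$ is a section of $qK_X$, where $q=(N+1)m_0+1$. Fix $E$ with center $x$, and number the $s_i$ so that $\ord_Ez_i\geq0$. This changes $\sigma$ only by a sign.

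Let $P\neq0$ be a homogeneous polynomial of degree $k$. The pair $(\bA^N,\frac1k\dv P(1,z))$ is log canonical, so
\begin{align*}
\tfrac1k\ord_EP(1,z)&\leq A_{dz_1\wedge\dots\wedge dz_N}(E)\\
&=A_X(E)+\ord_E(\dv\sigma)-(N+1)\ord_E(\dv s_0).
\end{align*}
With Lemma~\ref{lem-lct} this gives
\[ \ord_E(\dv P(s_0,\dots,s_N))\leq kqA_\sigma(E)\leq kq\tau A_X(E). \]
Take $k$ such that $kK_X$ is Cartier. Then the forms $P(s_0,\dots,s_N)$ give a subspace of dimension $\binom{k+N}{N}$ in $\cO_{X,x}/\{\ord_E>kq\tau A_X(E)\}$. Letting $k\to\infty$, we find $\widehat{\vol}(x,X)\geq(q\tau)^{-N}$.
\end{proof}

\begin{lem}\label{lem-gen}
The canonical ring of $X$ is generated in degrees at most $CV^{2N}$.
\end{lem}

\begin{proof}
Let $r$ be the largest index of a point of $X$. By Lemma~\ref{lem-index} it suffices to prove generation in degrees at most $Cr^2$.

\emph{Step 1.} Let $\cA=\bigoplus_{l\in\bZ}\cO_X(lK_X)$, and let $\cQ$ be a graded $\cA$-module with coherent pieces and support of dimension $k$. Let $T$ be the shift $l\mapsto l+1$. We claim that the function $l\mapsto\chi(\cQ_l)$ is annihilated by $\prod_{j=1}^r(T^j-1)^{k+1}$.

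We use induction on $k$. After filtering $\cQ$ we may assume that its support is irreducible. For some $j\leq r$ the divisor $jK_X$ is Cartier at the generic point of the support, so $\cQ$ and its shift $\cQ(j)$ are isomorphic near that point. Extend the graph of this isomorphism to a submodule of $\cQ\oplus\cQ(j)$. The kernels and cokernels of its two projections have smaller support, and $(T^j-1)\chi(\cQ_l)$ is an integral combination of their Euler characteristics. The claim follows.

Consequently, if $\chi(\cQ_l)$ is not identically zero, it does not vanish at $(N+1)r^2$ consecutive integers.

\emph{Step 2.} Let $Z_e$ be the intersection of the divisors of all sections of weights $1,\dots,e$. Suppose that $e\geq m_0$, so that $Z_e\neq X$, and let $Z$ be a component of $Z_e$. We find a section of weight at most $Ne+2+(N+1)r^2$ whose divisor does not contain $Z$.

Take $m$ divisible by $e!$ with $mK_X$ Cartier. Consider the subsystem of $|mK_X|$ spanned by the powers $s^{m/j}$ of the sections $s$ of weight $j\leq e$. Let $c$ be the log canonical threshold of its base ideal at the generic point of $Z$. On the local index one cover the divisors $\dv s$ are Cartier, and the maximal ideal of a klt local ring of dimension at most $N$ has threshold at most $N$. So there is a divisor $E$ with center $Z$ such that $A_X(E)\leq N\ord_E(\dv s)$ for all these $s$. Hence $cm\leq Ne$.

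Let $\pi:Y\to X$ be a log resolution of the system, with fixed part $F$. Write $\pi^*K_X\sim_\bQ H+G$ with $H$ ample and $G\geq0$. We may assume that $F$, $G$ and the exceptional locus together have simple normal crossing support, and that the coefficients of $G$ along $F$ are general. Fix a small rational $t>0$. Let $c'\leq c$ be the largest number such that $\Theta=c'F+tG$ has coefficient at most $A_X(E)$ along every prime divisor $E\subset Y$ with $\pi(E)\supset Z$. Equality holds for exactly one such divisor $E_0$. It is a component of $F$, so $\pi(E_0)=Z$. Put $\Theta'=\Theta-t'E_0$ with $0<t'\ll t$, and define
\[ \cJ_l(\Theta)=\pi_*\cO_Y(K_Y+\lceil(l-1)\pi^*K_X-\Theta\rceil). \]
This is the sheaf of sections $\eta$ of $lK_X$ such that $A_X(E)+\ord_E(\dv\eta)$ exceeds the coefficient of $E$ in $\Theta$ for all $E\subset Y$. Define $\cJ_l(\Theta')$ in the same way.

The sheaves $\cQ_l=\cJ_l(\Theta')/\cJ_l(\Theta)$ form a graded $\cA$-module. We have $\cQ_0\neq0$, as the function $1$ shows at the generic point of $Z$. So $\chi(\cQ_l)>0$ for large and divisible $l$. For $l\geq Ne+2$, both $(l-1)\pi^*K_X-\Theta$ and $(l-1)\pi^*K_X-\Theta'$ are ample, and Kawamata--Viehweg vanishing gives
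\[ \chi(\cQ_l)=h^0(\cJ_l(\Theta'))-h^0(\cJ_l(\Theta)). \]
By Step 1, for some $l\leq Ne+2+(N+1)r^2$ there is a section $\eta$ of $\cJ_l(\Theta')$ that is not in $\cJ_l(\Theta)$. It has $\ord_{E_0}(\dv\eta)=0$, as required.

\emph{Step 3.} Applying Step 2 at most $N$ times, each time to all components, we get $Z_e=\emptyset$ for some $e\leq Cr^2$. Take a homogeneous basis of the sections of weights $1,\dots,e$. Near every point one of its members is a unit of $\cA$, so its Koszul complex over $\cA$ is exact. We have $H^i(X,lK_X)=0$ for $i>0$ and $l\geq2$. Chasing through the complex, we see that every section of weight $l\geq(N+1)e+2$ lies in the ideal generated by the basis.
\end{proof}

\subsection{Hypersurface models}

In this subsection $Y$ is a nonsingular projective $n$-fold of general type, of volume at most $v$, over an algebraically closed field $K\supset\bC$.

\begin{lem}\label{lem-H}
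After blowing up $Y$, there is a big and base point free divisor $H$ such that the numbers $d=H^n$ and $a=(K_Y+(n+3)H)\cdot H^{n-1}$ satisfy $a\leq Cv$ and $a\leq Cd$.
\end{lem}

\begin{proof}
Starting from $m_0=m_0(n)$, put $m_{j+1}=1+(n+3)m_j$. Let $H_j$ be the moving part of $|m_jK_Y|$. We may assume that $H_0,\dots,H_{n+1}$ are free and that $Y$ maps to its canonical model. Let $L$ be the pull-back of the canonical divisor of that model. The classes $K_Y-L$, $m_jL-H_j$ and $H_{j+1}-H_j$ are effective.

Let $\Gamma$ be a general complete intersection curve of divisors $D_1,\dots,D_{n-1}$ chosen from the systems $|H_0|,\dots,|H_j|$. Put $D=K_Y+\sum D_i+4H_j$. By Kawamata--Viehweg vanishing, $|D|$ cuts out the complete system $|K_\Gamma+4H_j|$, so it has no base points on $\Gamma$. Since $m_{j+1}K_Y-D$ is effective,
\begin{equation}\label{eq-curve}
H_{j+1}\cdot\Gamma\ \geq\ D\cdot\Gamma\ \geq\ L\cdot\Gamma\ >\ 0.
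\end{equation}

For $0\leq j<n$ let $Y_j=H_1\cap\dots\cap H_j$ be a general intersection, of dimension $k=n-j$. By Siu's inequality \cite[Theorem 2.2.15]{Laz}, $tL-H_{j+1}$ is big on $Y_j$ whenever $t\,L^k\cdot Y_j>k\,L^{k-1}\cdot H_{j+1}\cdot Y_j$. Intersecting with $H_j^{k-1}$ and using \eqref{eq-curve}, we see that every such $t$ is at least $1$. Thus $L^{k-1}\cdot H_{j+1}\cdot Y_j\geq L^k\cdot Y_j/k$. For $H=H_n$ we obtain
\[ d\geq H_1\cdots H_n\geq L^n/n!. \]
Finally, \eqref{eq-curve} with $j=n$ gives $a\leq H_{n+1}\cdot H_n^{n-1}\leq m_{n+1}m_n^{n-1}L^n$.
\end{proof}

\begin{lem}\label{lem-param}
The variety $Y$ is birational to a hypersurface $F(x_1,\dots,x_{n+1})=0$ of degree $\delta\leq Cv$ in which $x_{n+1}^\delta$ has nonzero coefficient. One can choose $F$ so that its coefficient vector is a $K$-point of an irreducible affine variety $B_0$, defined over $\bC$, with $\dim B_0\leq Cv$ and $\deg B_0\leq v^{Cv}$.
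\end{lem}

\begin{proof}
\emph{Step 1: the model.} Take $H$, $d$, $a$ as in Lemma~\ref{lem-H}. General sections of $H$ define a morphism $h:Y\to\bP^n$ of degree $d\geq 2$. The preimage $\Gamma$ of a general line is a nonsingular curve whose genus $g$ satisfies $a=2g-2+4d$. Let $y$ be the ratio of two general sections of $K_Y+(n+3)H$. They restrict to general sections of $K_\Gamma+4H$, which separates subschemes of length $4$. By the usual dimension count, $(h,y)$ maps $\Gamma$ birationally onto a nodal curve in $\bP^1\times\bP^1$. This is an open condition on the line. So $Y$ is birational to a hypersurface of bidegree $(a,d)$ in $\bP^n\times\bP^1$ that is nodal over a general line.

Choose general affine coordinates $(x,u_1,\dots,u_{n-1})$ on $\bP^n$ and a general coordinate $y$ on $\bP^1$. Write the equation as
\[ F(x,u,y)=\sum_\alpha u^\alpha F_\alpha(x,y),\qquad F_\alpha\in W_{|\alpha|}, \]
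where $W_k$ is the space of polynomials of degree at most $a-k$ in $x$ and at most $d$ in $y$. The coefficient of $x^ay^d$ is nonzero. Thus $F_0=0$ is an irreducible plane curve of degree $e=a+d$ and geometric genus $g$. Its closure in $\bP^1\times\bP^1$ has $(a-1)(d-1)-g$ nodes, all in $\bA^2$.

\emph{Step 2: equations.} Fix a general $\lambda\in\bQ$. For $G\in W_0$ let $\Delta_G(x)$ be the discriminant of $G(x+\lambda y,y)$ as a polynomial of degree $e$ in $y$, and put $\Delta=\Delta_{F_0}$. As the origin is general, the degree and the number of distinct roots of $\Delta_{F(\cdot,u,\cdot)}$ are constant for $u$ near $0$. Hence $G=F(\cdot,u,\cdot)$ satisfies the following equations identically in $u$:
\begin{itemize}
\item the coefficients of $\Delta_G$ in degrees greater than $\deg\Delta$ vanish;
\item the Sylvester matrix of the remaining polynomial and its derivative has rank at most its rank at $G=F_0$.
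\end{itemize}
These are equations $P(G)=0$ of polynomially bounded degree with rational coefficients.

We claim that a vector $G\in W_0$ annihilated by all the differentials $dP_{F_0}$ vanishes at the nodes of $F_0$. Let $\dot\Delta$ be the derivative of the discriminant at $F_0$ in the direction $G$, and let $R=\gcd(\Delta,\Delta')$. A tangent vector to the locus of matrices of a given rank maps the kernel into the image. Applying this to the element $(\Delta'/R,-\Delta/R)$ of the kernel of the Sylvester map, we see that $R$ divides $\dot\Delta\,\Delta'/R-\dot\Delta'\,\Delta/R$. At a multiple root of $\Delta$, the polynomial $\Delta/R$ vanishes and $\Delta'/R$ does not. So $\dot\Delta$ vanishes there.

Since $\lambda$ is general, the fiber of the projection through a node $p$ meets the curve doubly at $p$ and transversally elsewhere. The Weierstrass polynomial of degree $2$ at $p$ then shows that the value of $\dot\Delta$ at the corresponding double root is a nonzero multiple of $G(p)$. This proves the claim.

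Let $k\geq1$. A nonzero $G\in W_k$ vanishing at the nodes gives a nonzero section of a line bundle on $\Gamma$ of degree
\[ (a-k)d+ad-2\big((a-1)(d-1)-g\big)=2a+2d+2g-2-kd<3a-kd. \]
Therefore the common kernel of the $dP_{F_0}$ on $W_k$ has dimension $n_k\leq\max(0,3a-kd)$. Since $a\leq Cd$, we get $\sum_{\alpha\neq0}n_{|\alpha|}\leq Cv$.

\emph{Step 3: solving the equations.} For $\alpha\neq0$, the coefficient of $u^\alpha$ in $P(F(\cdot,u,\cdot))=0$ is an equation $dP_{F_0}(F_\alpha)=Q_{P,\alpha}$. Every term of $Q_{P,\alpha}$ is a polynomial in $F_0$ times a product of coefficients of $F_{\beta_1},\dots,F_{\beta_s}$, where $s\geq2$, $\beta_i\neq0$ and $\sum\beta_i=\alpha$.

For $1\leq k\leq a$ choose $n_k$ coordinates on $W_k$, and complete them to a basis of the dual space by some of the $dP_{F_0}$. Let $\rho(F_0)\neq0$ be the product over $k$ of the determinants of these bases. Let $z$ be the list of the chosen coordinates of all the $F_\alpha$. By Cramer's rule and induction on $|\alpha|$, the coefficients of $\rho^{2|\alpha|-1}F_\alpha$ are polynomials in $(F_0,z)$ over $\bQ$ of degree at most $(2|\alpha|-1)D$, with $D$ polynomially bounded. Here we use $\sum(2|\beta_i|-1)\leq2|\alpha|-2$. Thus $F=\Psi(F_0,z)$ for a rational map $\Psi$ of polynomially bounded degree that is regular at $(F_0,z)$, and $z$ has at most $Cv$ entries.

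\emph{Step 4: the degree.} The curve $F_0$ lies in the Severi variety, the closure of the locus of irreducible plane curves of degree $e$ and genus $g$. This variety is irreducible of dimension $3e+g-1$ \cite{Har}. By \cite[Theorem 1.6]{FM} its degree is a sum over labeled floor diagrams. These are certain graphs on $e$ labeled vertices with $e+g-1$ edges of weights at most $e$. A diagram contributes the product of the squares of its weights, times a number of orderings of a set with $3e+g-1$ elements. So the degree is at most
\[ e^{5(e+g-1)}(3e+g-1)!\leq v^{Cv}. \]
Let $B_0$ be the closure of the image under $\Psi$ of the product of the affine cone over the Severi variety with the space of the variables $z$. B\'ezout's theorem bounds its degree. A general linear change of the $n+1$ variables over $\bQ$ makes the coefficient of $x_{n+1}^\delta$ nonzero.
\end{proof}

\subsection{Towers of discriminants}

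Let $R$ be a $\bC$-algebra with a prime ideal $\mathfrak p$, and let $f\in R[x]$ be nonzero modulo $\mathfrak p$. Discard the leading coefficients of $f$ that lie in $\mathfrak p$. Then go through the principal subresultant coefficients of the remaining polynomial and its derivative, starting with the resultant, and discard them until one is not in $\mathfrak p$. Let $\dis(f)$ be the product of this one and the leading coefficient. If the remaining polynomial is constant, $\dis(f)$ is that constant.

Where the discarded elements vanish and $\dis(f)$ does not, the degree of $f$ and its number of distinct roots are constant \cite[Chapter 4]{BPR}. All these elements are polynomials of degree at most $2\deg f+1$ in the coefficients of $f$.

\begin{dfn}
Let $T$ be an affine variety, and let $f_j\in\cO(T)[x_1,\dots,x_j]$, $1\leq j\leq n+1$, be nonzero. Put $U_0=T$ and $U_j=\{f_j\neq0\}\subset U_{j-1}\times\bA^1$. We call $(f_j)$ a \emph{tower} over $T$ if
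\begin{enumerate}
\item the degree and the number of distinct roots of $f_j$ in the variable $x_j$ are constant on $U_{j-1}$; and
\item $x_j(x_j-1)$ divides $f_j$ for $j\leq n$.
\end{enumerate}
We write $Z\to T$ for the reduced zero set of $f_{n+1}$ in $U_n\times\bA^1$.
\end{dfn}

Let $(S,0)$ be a nonsingular affine curve, and consider a tower over $T$, where $T=S$ or $T=S\setminus\{0\}$. Let $L_j$ be the splitting field of $f_1,\dots,f_{j+1}$ over $\bC(S)(x_1,\dots,x_j)$, each $f_i$ being regarded as a polynomial in its last variable. The normalization $V_j$ of $U_j$ in $L_j$ is an \'etale Galois cover. Let $I_j$ be the family of cross-ratios
\begin{equation}\label{eq-cross}
\gamma=\frac{x_i-\alpha}{\beta-\alpha},\qquad i\leq j,\quad \alpha\neq\beta\ \text{ roots of }f_i.
\end{equation}
It contains $x_1,\dots,x_j$. Let $Y_j$ be the normalization in $L_j$ of the closure of the image of $V_j$ in $S\times(\bP^1)^{I_j}$. It contains $V_j$ as the preimage of $U_j$. Put $\partial_j=Y_j\setminus V_j$.

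\begin{lem}\label{lem-toroidal}
The pair $(Y_j,\partial_j)$ is toroidal, and so log canonical. If $T=S$, then locally in the analytic topology it is the product of a toric pair with a disc in $S$.
\end{lem}

\begin{proof}
This is clear for $j=0$. Assume it for $j-1$. The roots of $f_j$ and $\infty$ define a morphism from $V_{j-1}$ to a moduli space $M_{0,k}$ of pointed rational curves. We claim that it extends to $Y_{j-1}\to\overline M_{0,k}$.

Cross-ratios embed $\overline M_{0,k}$ in a product of lines, so it suffices to extend each cross-ratio $\lambda$ to a morphism to $\bP^1$. Both $\lambda$ and $1-\lambda$ are units on $V_{j-1}$. In a local toric model they are therefore units times characters $\chi^m$ and $\chi^{m'}$. On the cone of the model, $m'=0$ where $m>0$, and $m'=m$ where $m<0$. By linearity, $m$ cannot take both signs. Thus $\lambda$ or $1/\lambda$ is regular, which proves the claim.

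Let $\mathcal C\to Y_{j-1}$ be the pull-back of the universal curve. Near a node of a fiber it is given by $ww'=\chi^m$. So it is toroidal, with boundary the sections and the preimage of $\partial_{j-1}$. The functions \eqref{eq-cross} with $i=j$ are morphisms $\mathcal C\to\bP^1$, and on every component of a fiber one of them is nonconstant. Hence $\mathcal C$ is finite over $S\times(\bP^1)^{I_j}$, and $Y_j$ is its normalization in $L_j$. This cover is \'etale away from the boundary, so locally it is the toric cover given by a sublattice. When $T=S$, both steps preserve the local product structure.
\end{proof}

\begin{lem}\label{lem-equi}
Suppose that $T=S$ and that one fiber $Z_t$ is irreducible. Then there is a smooth projective family $W\to S$ with connected fibers such that $Z_t$ is a dense open subset of $W_t$ for every $t$.
\end{lem}

\begin{proof}
The \'etale cover $Z\to U_n$ is connected, so $Z=V_n/G$ for a subgroup $G$ of the Galois group, and $G$ acts on $(Y_n,\partial_n)$. Near a point of $Y_n$, a coordinate vector field of $S$ lifts to a vector field tangent to $\partial_n$. Average it over the stabilizer of the point and integrate. This shows that $(Y_n/G,\partial_n/G)$ is also locally a product over $S$. Its functorial resolution $W$ \cite[Chapter 3]{Ko07} is then smooth over $S$, and $Z$ is dense in every fiber. One fiber of $W$ is connected, so all are.
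\end{proof}

\begin{lem}\label{lem-anchor}
Suppose that $T=S\setminus\{0\}$, and let $\cX\to S$ be a smoothing of $X$ that is birational to $Z$ over $S$. Let $\sum p_iy^i$, with $p_i\in\bC(S)(x_1,\dots,x_n)$, be a nonzero scalar multiple of $\prod_{\gamma\in I_n}(y-\gamma)$. Then for every component $X'$ of $X$ there are $n$ quotients $p_i/p_k$ that restrict to algebraically independent rational functions on $X'$.
\end{lem}

\begin{proof}
Choose sections $\eta_0,\dots,\eta_s$ of some $l(K_\cX+X)$ that embed $\cX$ over $S$, with $\eta_0$ not vanishing along $X'$. Since $(\cX,X)$ is log canonical and $\cX$ is canonical, their pull-backs to $Y_n$ have at most logarithmic poles over $0$ and are regular elsewhere. So they are sections of $l(K_{Y_n}+\partial_n)$.

Let $E$ be a divisor over $Y_n$ lying above $X'$. Then $A_{\eta_0}(E)=0$. By \eqref{eq-A} and Lemma~\ref{lem-toroidal}, $\eta_0$ generates $l(K_{Y_n}+\partial_n)$ at the generic point of the center of $E$. Thus the functions $\eta_i/\eta_0$ are regular there. Their residues generate $\bC(X')$, so the center has dimension $n$. The morphism $Y_n\to S\times\bP^{|I_n|}$ defined by the $p_i$ is finite. Hence the image of the center also has dimension $n$, which is the assertion.
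\end{proof}

\section{Proof of effective boundedness}

Let $X_0$ be a smoothable stable $n$-fold of volume $v_0\leq v$, and let $\Mbar$ be the moduli space of stable $n$-folds of volume $v_0$. Apply Lemma~\ref{lem-param} to a resolution of the geometric generic fiber of a smoothing of $X_0$. We get a variety $B_0\subset\bA^M$ and a point $b^*\in B_0(K)$. Write $F_b$ for the polynomial with coefficient vector $b$.

Put $f_{n+1}=F_b\in\bC[b,x_1,\dots,x_{n+1}]$, and define successively
\[ f_j=x_j(x_j-1)\dis(f_{j+1})\quad(j=n,\dots,1),\qquad f_0=\dis(f_1). \]
Here $\dis$ is taken in the last variable, with respect to the prime ideal of polynomials that vanish identically in $x$ at $b=b^*$. All these polynomials, and all the discarded elements, have polynomially bounded degree. Consider the locus of $b\in B_0$ where the discarded elements vanish identically in $x$, and let $B$ be an irreducible component of it containing $b^*$. By B\'ezout's theorem,
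\[ \dim B\leq Cv,\qquad \deg B\leq v^{Cv}. \]
The $f_j$ form a tower over $B^\circ=B\cap\{f_0\neq0\}$, and $b^*\in B^\circ(K)$.

The point $b^*$ spreads out to a curve mapping to $B^\circ$, along which the $Z_b$ are birational to general fibers of our smoothing. Any two points of $B^\circ$ are joined by an irreducible curve. So Lemma~\ref{lem-equi} and Theorem~\ref{thm-quoted}(4) show that every $Z_b$ is irreducible and birational to a variety of general type of volume $v_0$. Let $\mu(b)\in\Mbar$ be its canonical model.

By invariance of plurigenera, the relative canonical model of a smooth family has the canonical models as its fibers. Hence $\mu$ is a morphism on every nonsingular curve mapping to $B^\circ$. It is also a morphism on a dense open subset $B_1\subset B^\circ$, over which a resolution of the generic fiber spreads out. It follows that the closure of $\mu(B_1)$ contains $\mu(B^\circ)$, and therefore contains $[X_0]$. This remains true when we shrink $B_1$.

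We now construct the blow-up of $B$. Over $\bC(B)(x_1,\dots,x_{j-1})$, the square-free part of $f_j$ is the quotient of $f_j$ by a subresultant polynomial. The product
\[ \prod_{\alpha\neq\beta}\big((\beta-\alpha)y-x_j+\alpha\big) \]
over its roots is symmetric in them. We multiply these products for $j=1,\dots,n$ and clear denominators. The result is a polynomial $\sum p_i(b,x)y^i$ of polynomially bounded degree. After shrinking $B_1$, it satisfies the hypothesis of Lemma~\ref{lem-anchor} over every curve mapping to $B_1$.

Let $\mathbf g=(g_1,\dots,g_n)$ be a tuple of quotients $p_i/p_k$ that are algebraically independent over $\bC(B)$. The number of such tuples is polynomially bounded. For each $j\leq n+1$ there is a nontrivial relation
\[ Q_{\mathbf g,j}(b;g_1,\dots,g_n,x_j)=0 \]
on the generic hypersurface over $B$, of polynomially bounded degree in all its variables. To see this, let $D$ bound the degrees of the $p_i$. There are $e^{n+1}$ monomials in $g_1,\dots,g_n,x_j$ with all exponents less than $e$. After clearing denominators and reducing modulo $F_b$, they lie in a space of dimension at most $\delta(e(nD+1)+1)^n$. So they are dependent for a polynomially bounded $e$, and Cramer's rule bounds the degree in $b$.

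Taking $\dis$ in the last variable, with respect to the ideal of $B\times\bA^n$, put
\[ \Delta(b;y_1,\dots,y_n)=\prod_{\mathbf g,j}\dis\big(Q_{\mathbf g,j}(b;y_1,\dots,y_n,\cdot)\big). \]
This polynomial has polynomially bounded degree. Its coefficients with respect to $y$ define a rational map $B\dashrightarrow\bP^{M'}$, which we may assume to be a morphism on $B_1$. Let $B'\subset\bP^M\times\bP^{M'}$ be the closure of its graph. In the Segre embedding,
\begin{equation}\label{eq-deg}
\deg B'\leq v^{Cv}.
\end{equation}
Let $B''\subset B'\times\Mbar$ be the closure of the graph of $\mu|_{B_1}$. Its image in $\Mbar$ contains $[X_0]$.

\begin{lem}\label{lem-finite}
The projection $B''\to B'$ is finite.
\end{lem}

\begin{proof}
The morphism is projective, so it suffices to show that its fibers are countable. Fix a point $(b,[\Delta_0])\in B'$, and let $[X]$ lie in the fiber over it. Approach this point of $B''$ along a nonsingular curve $(S,0)$ with $S\setminus\{0\}$ mapping to $B_1$. After a finite base change we get a smoothing $\cX\to S$ of $X$ that is birational to the pull-back of $Z$. Let $X'$ be the normalization of a component of $X$, and let $D'$ be the conductor on $X'$. Then $(X',D')$ is log canonical, $D'$ is reduced, and $K_{X'}+D'$ is ample.

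\emph{Step 1: $X'$ is birational to a connected finite \'etale cover $V$ of $\bA^n\setminus\{\Delta_0=0\}$.} Take the tuple $\mathbf g$ given by Lemma~\ref{lem-anchor}. Its Jacobian with respect to $x$ does not vanish over $S$, so it is one of the tuples used to define $\Delta$. It gives a generically finite rational map $\cX\dashrightarrow S\times\bA^n$, under which $X'$ dominates $\{0\}\times\bA^n$.

Shrink $S$ and rescale $\Delta$ by a function on $S$, so that it specializes to $\Delta_0$ over $0$. Let $\Omega=\{\Delta\neq0\}\subset S\times\bA^n$, and let $\Omega'$ be its normalization in $\bC(\cX)$. This field is generated over $\bC(\Omega)$ by the $x_j$, which are roots of the $Q_{\mathbf g,j}$. So $\Omega'\to\Omega$ is \'etale over $S\setminus\{0\}$. By Abhyankar's lemma, after a further base change it is also \'etale over the generic point of $\Omega_0$. It is then \'etale by purity of the branch locus. The base change does not affect $X$, and $X'$ is birational to a component $V$ of $\Omega'_0$.

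The fundamental group of $\bA^n\setminus\{\Delta_0=0\}$ is finitely generated, so there are countably many possible $V$. For each of them fix a simple normal crossing compactification $(\overline V,\partial)$.

\emph{Step 2: for a given $V$ there are countably many possible pairs $(X',D')$.} Take sections that generate some line bundle $l(K_\cX+X)$. As in the proof of Lemma~\ref{lem-anchor}, they are also sections of $l(K_{\Omega'}+\Omega'_0)$. Their residues generate $l(K_{X'}+D')$, and they are regular on $V$ because $\Omega'$ is smooth over $S$. By \eqref{eq-A}, $A_{X',D'}(E)\geq1$ for every prime divisor $E\subset V$. As $(X',D')$ is log canonical, we get an inclusion of log canonical rings
\[ R(X',D')\subset R(\overline V,\partial). \]

A form $\eta\in R(\overline V,\partial)$ lies in the subring exactly when $A_\eta(E)\geq1$ for all prime divisors $E\subset X'$ not contained in $D'$. Now $A_\eta(E)\geq A_{\overline V,\partial}(E)$, and the latter is a nonnegative integer. So the condition is automatic unless $A_{\overline V,\partial}(E)=0$. The pair $(\overline V,\partial)$ has countably many divisors of log discrepancy zero, namely the toroidal ones, and only finitely many of them appear on $X'$. Hence there are countably many possible subrings. The subring determines $X'$ as its Proj, and it determines $D'$ as the polar locus of its elements.

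\emph{Step 3.} The variety $X$ is determined by its normalization together with an involution of the normalized conductor that preserves the different \cite[Chapter 5]{Ko13}. The normalized conductor with the different is a log canonical pair with ample log canonical divisor, so it has finitely many automorphisms. Thus there are countably many possible $X$.
\end{proof}

\begin{lem}\label{lem-total}
There are a nonsingular projective curve $S'$ of genus at least $2$ and a projective morphism $\cX\to S'$ having $X_0$ as a fiber, such that $\cX$ is canonical, $K_{\cX/S'}$ is nef and relatively ample, and $K_\cX^{n+1}\leq v^{Cv}$.
\end{lem}

\begin{proof}
Choose $b''\in B''$ over $[X_0]$ and a finite linear projection $B'\to\bP^{\dim B}$. By Lemma~\ref{lem-finite}, the irreducible variety $B''$ is finite over $\bP^{\dim B}$. By going down, every component of the preimage of a line dominates the line. Take a general line through the image of $b''$, and a component of its preimage through $b''$. This curve meets $B_1$, so it maps birationally onto a curve in $B'$ of degree at most $\deg B'$. Let $S$ be its normalization, with a point $0$ over $b''$. (If $B$ is a point, take $S=\bP^1$.) By \eqref{eq-deg}, the genus $g$ of $S$ and the degree of $S\to\bP^M$ are at most $v^{Cv}$.

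Next we bound the base change needed for stable reduction at $0$. Let $W\to S$ be a nonsingular projective model of the pull-back of $Z$, such that the fiber $W_0$ has simple normal crossing support. Subtracting a small multiple of $W_0$ from the boundary makes $(W,(W_0)_{\rm red})$ klt. So this pair has a log canonical model $(W^c,\sum E_i)$ over $S$. If $\sum m_iE_i$ is its fiber over $0$, then
\[ \sum_im_i\Big(K_{W^c}+\sum_j E_j\Big)^n\cdot E_i=v_0. \]
By \eqref{eq-eps}, $\sum m_i\leq Cv$. Hence $e=2\prod m_i\leq\exp(Cv)$.

Choose a rational function on $S$ with $2g+3$ simple zeros, one of them at $0$, and $2g+3$ simple poles. Let $S'\to S$ be obtained by extracting its $e$-th root. The genus $g'$ of $S'$ satisfies $2\leq g'\leq v^{Cv}$. Near the fiber over $0$, the normalization of $W^c\times_SS'$ has reduced special fiber, is log canonical with this fiber as boundary, and has relatively ample canonical divisor. So it is a smoothing there. Its special fiber is $X_0$, by the choice of $b''$.

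Let $\cX$ be the relative canonical model of a resolution $W'$ of $W\times_SS'$. By uniqueness it agrees with this smoothing near $X_0$. The direct images of the sheaves $\omega_{W'/S'}^{\otimes l}$ are nef \cite{Kaw}, so $K_{\cX/S'}$ is nef. In particular $K_\cX$ is ample.

Finally, $\cX$ is birational to an irreducible hypersurface in $S'\times\bP^{n+1}$ of numerical class $\alpha f+\delta h$. Here $f$ is the class of a fiber, $h$ is the hyperplane class, and $0\leq\alpha\leq v^{Cv}$. Pluricanonical forms on $W'$ give sections of the powers of the dualizing sheaf of this hypersurface. By adjunction,
\[ K_\cX^{n+1}\leq\big((2g'-2+\alpha)f+\delta h\big)^{n+1}\cdot(\alpha f+\delta h)\leq(n+2)(2g'+\alpha)\delta^{n+1}, \]
which is at most $v^{Cv}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
Take $\cX$ as in Lemma~\ref{lem-total}. By Lemma~\ref{lem-gen}, its canonical ring is generated in degrees at most $v^{Cv}$. For $l\geq2$ the divisor $(l-1)K_\cX-X_0$ is ample, because $K_{\cX/S'}$ is nef and relatively ample and $\deg K_{S'}\geq2$. So $H^1(\cX,lK_\cX-X_0)=0$, and the restriction
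\[ H^0(\cX,lK_\cX)\to H^0(X_0,lK_{X_0}) \]
is surjective. Thus the canonical ring of $X_0$ is generated in degrees at most $v^{Cv}$. At every point of $X_0$ some generator trivializes the corresponding multiple of $K_{X_0}$, which bounds the index.
\end{proof}

\subsection{Lower bounds}

For coprime integers $0<a<r$, the Wahl singularity $\frac1{r^2}(1,ra-1)$ has index $r$ and a $\bQ$-Gorenstein smoothing. Its minimal resolution is a chain of rational curves of self-intersections $-b_1,\dots,-b_\ell$. The standard recursive description of these chains (see \cite{HP,RU}) shows that $\sum(b_i-2)=\ell+1$, that resolving lowers $K^2$ by $\ell$, and that $\ell+1$ is the sum of the partial quotients of $r/a$.

\begin{lem}\label{lem-example}
There is a normal stable surface with $K^2\leq C\ell^2$ that contains this singularity and has a smoothing with nonsingular general fiber.
\end{lem}

\begin{proof}
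Start with a fiber $C_0$ of $\bP^1\times\bP^1\to\bP^1$. For $i=0,\dots,\ell$ blow up a very general point of $C_i$, and call the exceptional curve $C_{i+1}$. Then blow up $b_i-2$ very general points of $C_i$, for $1\leq i\leq\ell$. We get a surface $Y$ with $K_Y^2=6-2\ell$. Its special fiber is reduced, and consists of the Wahl chain $C_1,\dots,C_\ell$ and $e=\ell+3$ curves of self-intersection $-1$. Let $f$ be the class of a fiber.

We claim that every irreducible curve $\Gamma$ with $k=\Gamma\cdot f>0$ satisfies $\Gamma^2\geq-k$. This holds on $\bP^1\times\bP^1$, and we check that each blow-up preserves it. Suppose that $\Gamma$ has multiplicity $m>0$ at the center. Then $m\leq k$. The center is very general on a vertical curve, so $\Gamma$ moves in a nontrivial family of irreducible curves having a point of multiplicity at least $m$. For such a family $\Gamma^2\geq m(m-1)$, by \cite{EL}. So the strict transform has self-intersection at least $-m\geq-k$.

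The components of the special fiber are part of a basis of the unimodular lattice $\operatorname{Pic}Y$. So there is a divisor $H$ of degree $0$ on $C_1,\dots,C_\ell$ and of degree $1$ on the other components. Then $H\cdot f=e$, and after adding a multiple of $f$ we have $5e^2\leq H^2\leq6e^2$. For classes $D$, $D'$ of positive degrees $k$, $k'$ on $f$, the Hodge index theorem gives $(D/k-D'/k')^2\leq0$. Applying this to the three pairs formed from $\Gamma$, $H$ and $-K_Y$, we get
\[ H\cdot\Gamma\geq2ke,\qquad K_Y\cdot\Gamma\leq k\ell/2,\qquad K_Y\cdot H\leq e\ell/2. \]

Let $\pi:Y\to Z$ contract the Wahl chain. The singularity is rational, so $H$ descends to a Cartier divisor on $Z$, which is ample by Nakai's criterion. We have $\pi^*K_Z=K_Y+\sum_{i=1}^\ell c_iC_i$ with $0<c_i<1$. Hence $\pi^*K_Z\cdot\Gamma\leq k(\ell/2+1)\leq H\cdot\Gamma$, and $K_Z$ is negative on the vertical curves of $Z$. So $H-K_Z$ is nef. By effective base point freeness \cite{Ko93}, there is an absolute constant $m\geq5$ such that $|mH|$ is free. By the cone theorem, $K_Z+mH$ is ample.

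The space $H^2(Z,T_Z)$ is dual to $\operatorname{Hom}(T_Z,\omega_Z)$. It vanishes, because on a general fiber these sheaves restrict to $\cO(2)\oplus\cO$ and $\cO(-2)$. Thus there are no local-to-global obstructions, and $Z$ has a $\bQ$-Gorenstein deformation to a nonsingular surface \cite{LP,HP}. Since $H^2(Z,\cO_Z)=0$, the divisor $H$ extends, and the deformation can be taken to be projective over a curve.

A general member of $|2mH|$ is nonsingular and avoids the singular point. It extends to the deformation, because $H^1(Z,2mH)=0$. The double cover branched along this extension is the required smoothing. Its special fiber has volume $2(K_Z+mH)^2\leq C\ell^2$, since $K_Z^2=6-\ell$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-lower}]
Take $a$ and $r$ to be consecutive Fibonacci numbers, so that $\ell\leq C\log r$. Multiply the surface of Lemma~\ref{lem-example} by $n-2$ curves of genus $2$. The product has a point of index $r$ and volume at most $C(\log r)^2$.
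\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-nu}]
Let $e\leq v^{Cv}$ bound the degrees of the generators in Theorem~\ref{thm-main}, and put $\Lambda=\operatorname{lcm}(1,\dots,e)\leq3^e$. In a monomial of degree at least $e\Lambda$, the generators of some one degree contribute at least $\Lambda$. So the monomial has a factor of degree exactly $\Lambda$. It follows that the $e\Lambda$-th Veronese subring is generated in degree one. Hence $\nu(n,v)\leq e3^e$, which gives the upper bound.

For the lower bound we use the theorem of Bourgain and Kontorovich \cite{BK}. It provides constants $A$ and $c>0$ such that all but $O(R^{1-c/\log\log R})$ of the integers $r\in[R/2,R]$ are denominators of reduced fractions $a/r$ with partial quotients at most $A$. For large $R$ these integers include at least half of the primes in $[R/2,R]$, and for each of them $\ell\leq C\log R$. Take $R=\exp(c'\sqrt v)$ with $c'=c'(n)$ small. As in the previous proof, each of these primes is the index of a point on a smoothable stable $n$-fold of volume at most $v$. So their product divides $\nu(n,v)$, and the prime number theorem gives $\log\nu(n,v)\geq R/5$ for large $v$.
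\end{proof}

\end{document}
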